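\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\UC}{\mathtt{UC}}
\newcommand{\Ann}{\mathtt{Ann}}
\newcommand{\id}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{The Random-Cluster Model with $q<1$: Uniqueness and Mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The random-cluster model with cluster weight $q<1$ has no FKG inequality, and the usual construction of its thermodynamic limit breaks down. We prove that on $\Z^d$, $d\geq 2$, it has exactly one translation invariant Gibbs measure for every edge weight $p$. When $p$ exceeds the threshold of Bernoulli percolation, we prove that there are no other Gibbs measures, and that boundary conditions are forgotten at an almost exponential rate. The methods extend to $q\to0$. They give the uniform connected subgraph of $\Z^d$ for $d\geq3$, and a unique translation invariant Gibbs measure for the arboreal gas at every temperature.
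\end{abstract}

\maketitle

\section{Introduction}

The random-cluster model weights Bernoulli percolation by a factor $q$ per cluster. For $q\geq1$, its infinite volume theory rests on positive association \cite{Gri95,Gri06}. The range $q<1$, whose endpoint contains the uniform connected subgraph, the uniform forest and the uniform spanning tree, is far less understood. There the model is conjectured to be negatively correlated \cite{GW,Kahn}, \cite[Section 3.9]{Gri06}. In the absence of such an inequality, it has remained an open problem whether the finite volume measures converge and whether the infinite volume measure is unique. We settle this problem for translation invariant measures at all parameters, and for arbitrary boundary conditions above the threshold $p_c=p_c(\Z^d)$ of Bernoulli bond percolation.

Let $G$ be a finite connected subgraph of $\Z^d$, and let $\partial G$ be the set of its vertices incident to an edge outside $G$. A \emph{boundary condition} is a partition $\xi$ of $\partial G$, and $G/\xi$ is the graph in which each class is identified to a point. For $p\in(0,1)$ and $q>0$, set
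\[
\phi^\xi_{G,p,q}[\omega]\propto v^{|\omega|}q^{\kappa^\xi(\omega)},\qquad v=\frac{p}{1-p},\qquad \omega\subseteq E(G),
\]
where $\kappa^\xi(\omega)$ counts the clusters of $\omega$ in $G/\xi$. We define $\phi^\xi_{G,p,0}$ as the limit $q\downarrow0$. It is Bernoulli percolation $\Prb_p$ on $G/\xi$ conditioned to be connected.

Write $\Lambda_n$ for the graph induced on $[-n,n]^d\cap\Z^d$. We call a probability measure on $\{0,1\}^{E(\Z^d)}$ \emph{Gibbs} if, for every $n$, its marginal on $\Lambda_n$ is a convex combination of the measures $\phi^\xi_{\Lambda_n,p,q}$. This wide definition covers the DLR measures and all subsequential limits of finite volume measures, including those on tori.

\begin{theorem}\label{thm:main}
For any $d\geq2$ and $p\in(p_c,1)$, there exist $c,C>0$ such that for all $q\in[0,1]$, all $n\geq2$, all events $A$ depending on the edges of $\Lambda_n$ and all boundary conditions $\xi,\xi'$,
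\begin{equation}\label{eq:main}
\big|\phi^\xi_{\Lambda_{2n},p,q}[A]-\phi^{\xi'}_{\Lambda_{2n},p,q}[A]\big|\leq C\exp\Big(-\frac{cn}{(\log n)^{d+2}}\Big).
\end{equation}
In particular, there is a unique Gibbs measure, and it equals $\lim_N\phi^{\xi_N}_{G_N,p,q}$ for every exhaustion $G_N\nearrow\Z^d$ and every choice of $\xi_N$.
\end{theorem}

Since $p_c(\Z^d)<1/2$ for $d\geq3$ (see \cite{Gri99}), we may take $p=1/2$ and $q=0$.

\begin{corollary}\label{cor:ucs}
Let $d\geq3$ and let $G_N\nearrow\Z^d$ be finite and connected. A uniformly chosen connected spanning subgraph of $G_N$ converges in distribution, and the limit does not depend on the exhaustion.
\end{corollary}

This is the counterpart for connected subgraphs of Pemantle's theorem for spanning trees \cite{Pem}. The next two results place no restriction on $p$. A function is \emph{local} if it depends on finitely many edges, and $f_x$ denotes the translate of $f$ by $x\in\Z^d$.

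\begin{theorem}\label{thm:invariant}
For any $d\geq2$, $p\in(0,1)$ and $q\in[0,1]$, there is exactly one translation invariant Gibbs measure $\phi_{\Z^d,p,q}$. It is the limit of the random-cluster measures on the tori $(\Z/N\Z)^d$, and it is mixing under translations. For every local $f$, the map $p\mapsto\phi_{\Z^d,p,q}[f]$ is locally Lipschitz.
\end{theorem}

\begin{theorem}\label{thm:interface}
Let $d\geq2$, $p\in(0,1)$ and $q\in(0,1]$. For any Gibbs measure $\nu$ and any local $f$,
\[
\sum_{x\in\Lambda_n}\big(\nu[f_x]-\phi_{\Z^d,p,q}[f]\big)^2=o(n^{d-1}).
\]
In particular, a Gibbs measure invariant under $d-1$ linearly independent translations equals $\phi_{\Z^d,p,q}$.
\end{theorem}

Thus, for $0<q<1$ there is neither phase coexistence nor a rigid interface in any dimension. Both occur for large $q$, the latter when $d\geq3$ \cite{CK}, \cite[Chapter 7]{Gri06}. Theorem \ref{thm:invariant} also holds for the arboreal gas (Theorem \ref{thm:forest}), which has been studied in infinite volume through subsequential limits \cite{BCH,BCHS,HH}.

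The earlier uniqueness results that we know of for $q<1$ start from the stochastic comparison
\[
\Prb_p\preceq\phi^\xi_{G,p,q}\preceq\Prb_{p'},\qquad p'=\frac{p}{p+q(1-p)}.
\]
Disagreement percolation \cite{BM} then gives uniqueness when $p'<p_c$, and when $d=2$ and $p\geq1/2$; see also \cite[Section 5.8]{Gri06}. Beffara, Faipeur and Oke \cite{BFO} recently enlarged these regions by improving the comparison. Theorem \ref{thm:main} is therefore new only for $d\geq3$. Arguments of that kind look for a separating surface on which two configurations are forced to agree, and in higher dimensions a barely supercritical percolation does not supply one. Theorems \ref{thm:invariant} and \ref{thm:interface} include the critical region and are, to our knowledge, new in every dimension.

Our starting point is the work of Hansen and Klausen \cite{HK} on the loop O(1) and random current models. They observed that Pisztora's argument \cite{Pis} for the uniqueness of the cluster crossing an annulus survives conditioning on any increasing event, and that a unique crossing hides the exterior from the interior. For $q<1$, the weight $q^{\kappa(\omega)}$ is increasing in $\omega$. Hence the random-cluster measure is a mixture of Bernoulli measures conditioned on increasing events, and their observation applies.

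In \cite{HK}, the argument is completed by the known mixing of the FK-Ising model, which has no analogue here. We replace it by a Poincar\'e inequality, valid for $q\leq1$ on every graph, which belongs to the theory of log-concave polynomials \cite{ALOV,BH,CCCYZ}. For finite range interactions, a uniform spectral gap is known to imply spatial mixing \cite{SZ}. The random-cluster interaction has infinite range, and unique crossings are what make it local enough.

\subsection{Organisation of the paper}
Section \ref{sec:setup} records the Poincar\'e inequalities and the screening property of unique crossings. Theorems \ref{thm:main} and \ref{thm:invariant} are proved in Section \ref{sec:proofs}, where the geometric input is Theorem \ref{thm:UC}. In Section \ref{sec:interface}, we replace a unique crossing by a small number of crossings to prove Theorem \ref{thm:interface}. Section \ref{sec:forest} treats the arboreal gas. The appendix contains a short proof of the Poincar\'e inequalities.

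\subsection{Open problems}
When $p\leq p_c\leq p'$, our results leave room for Gibbs measures that deviate from $\phi_{\Z^d,p,q}$ by less than an interface would.

\begin{question}
For $q<1$, is every Gibbs measure translation invariant?
\end{question}

The logarithm in \eqref{eq:main} comes from asking for a unique crossing in an entire thin annulus.

\begin{question}
For $d\geq3$, does \eqref{eq:main} hold with right-hand side $Ce^{-cn}$?
\end{question}

\section{Setup, notation and basic properties}\label{sec:setup}

We identify a configuration with its set of open edges and write $\mu[f]$ for expectations. It is convenient to allow any finite multigraph $\mathsf G$ with edge weights $v_e\in(0,\infty)$. For $q\in(0,1]$, its random-cluster measure is
\[
\mu[\omega]\propto q^{\kappa(\omega)}\prod_{e\in\omega}v_e .
\]
Given all other edges, the odds that $e$ is open are
\begin{equation}\label{eq:odds}
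\frac{\mu[\omega\cup e]}{\mu[\omega\setminus e]}=
\begin{cases}v_e&\text{if the endpoints of $e$ are connected in $\omega\setminus e$,}\\ v_e/q&\text{otherwise.}\end{cases}
\end{equation}
In particular, an edge of weight $v=p/(1-p)$ is open with conditional probability at least $p$.

Say that $\mathsf G$ \emph{extends} a box $\Lambda$ if it arises from $\Lambda$, with weights $v$, by adding vertices and edges and identifying vertices, none of which involves a vertex of $\Lambda\setminus\partial\Lambda$. Examples are $G/\xi$ for $G\supseteq\Lambda$, and large tori. Let $\zeta_\Lambda(\omega)$ be the partition of $\partial\Lambda$ that groups vertices which are identified in $\mathsf G$ or joined by an open path avoiding $E(\Lambda)$. The spatial Markov property reads
\begin{equation}\label{eq:SMP}
\mu\big[\omega|_{E(\Lambda)}\in\cdot\;\big|\;\omega|_{E(\mathsf G)\setminus E(\Lambda)}\big]=\phi^{\zeta_\Lambda(\omega)}_{\Lambda,p,q}.\tag{SMP}
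\end{equation}
It passes to the limit $q\downarrow0$.

For a function $F$ of the configuration, put
\[
\nabla_eF(\omega)=F(\omega\cup e)-F(\omega\setminus e),\qquad \|F\|^2=\sum_e\max_\omega|\nabla_eF(\omega)|^2 .
\]

\begin{proposition}\label{prop:poincare}
For any finite weighted multigraph, any $q\in(0,1]$ and any $F$,
\begin{align}
\Var_\mu[F]&\leq\sum_e\mu\big[\id_{e\notin\omega}(\nabla_eF)^2\big],\label{eq:Pclosed}\\
\Var_\mu[F]&\leq\sum_e\mu\big[\id_{e\in\omega}(\nabla_eF)^2\big].\label{eq:Popen}
\end{align}
In particular, $\Var_\mu[F]\leq\|F\|^2$.
\end{proposition}

Inequalities of this type are known. A proof and references are given in Appendix \ref{sec:poincare}.

For $m,k\geq1$, let $\Ann_{m,k}$ be the graph formed by the edges of $\Lambda_{m+k}$ that are not in $\Lambda_m$. A cluster of $\omega|_{\Ann_{m,k}}$ is \emph{crossing} if it meets both $\partial\Lambda_m$ and $\partial\Lambda_{m+k}$. Let $\UC_{m,k}$ be the event that there is at most one crossing cluster. The next lemma is the screening mechanism used in \cite{HK}.

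\begin{lemma}\label{lem:screen}
Suppose that $\mathsf G$ extends $\Lambda_{m+k}$ and that $\omega\in\UC_{m,k}$. Then two vertices of $\partial\Lambda_m$ are in the same class of $\zeta_{\Lambda_m}(\omega)$ if and only if they are connected in $\omega|_{\Ann_{m,k}}$.
\end{lemma}

\begin{proof}
Consider an open path between $x,y\in\partial\Lambda_m$ that avoids $E(\Lambda_m)$. If it does not reach $\partial\Lambda_{m+k}$, it lies in the annulus. Otherwise, its initial and final segments show that $x$ and $y$ both belong to crossing clusters, and these coincide. The converse is immediate.
\end{proof}

\subsection{A convention on constants}
The constants $c,C>0$ may change from line to line. In Sections \ref{sec:mixing} and \ref{sec:UC}, they depend only on $d$ and $p$, and never on $q$. We mostly drop $p$ and $q$ from the notation.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Mixing from unique crossings: Proof of Theorem \ref{thm:main}}\label{sec:mixing}

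The geometric input is the following version of \cite[Theorem 3.1]{HK} for Bernoulli percolation and thin annuli. We prove it in Section \ref{sec:UC}.

\begin{theorem}\label{thm:UC}
Let $d\geq2$, $p>p_c$ and $m,k\geq1$. Let $\mu$ be a measure under which each edge of $\Ann_{m,k}$ is open with probability at least $p$ conditionally on all other edges. Then
\[
\mu[\UC_{m,k}]\geq1-C(m+k)^{2d}e^{-ck}.
\]
\end{theorem}

By \eqref{eq:odds}, this applies to the random-cluster measure on any graph extending $\Lambda_{m+k}$. We first deduce a stretched exponential estimate. The idea is to run a Glauber dynamics in which an edge may only flip when a unique crossing surrounds it. This dynamics is reversible and has finite range. It need not be irreducible, but it inherits the Poincar\'e inequality up to a small additive error.

\begin{proposition}\label{prop:stretched}
Let $d\geq2$, $p\in(p_c,1)$ and $q\in(0,1]$. For all $n>r\geq1$, all $[0,1]$-valued functions $f$ of the edges of $\Lambda_{n-r}$, and all $\xi,\xi'$,
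\[
\big|\phi^\xi_{\Lambda_n}[f]-\phi^{\xi'}_{\Lambda_n}[f]\big|\leq Cn^{2d}\exp\big(-cr^{1/(d+2)}\big).
\]
\end{proposition}

\begin{proof}
Put $K=\lfloor r^{1/(d+2)}\rfloor$. By adjusting $C$, we may assume that $K\geq2$, so that $r\geq4K$.

\emph{Step 1: A single change of boundary condition.}
Suppose first that $\xi'$ arises from $\xi$ by merging two classes. Add to $\Lambda_n/\xi$ an edge $e_*$ between these classes, and let $\mu$ be the random-cluster measure on the resulting graph. Choose the weight of $e_*$ so that it is open with probability $1/2$. Given that $e_*$ is closed, the other edges have law $\phi^\xi_{\Lambda_n}$. Given that it is open, they have law $\phi^{\xi'}_{\Lambda_n}$. Hence, with $g=\id_{e_*\in\omega}$,
\begin{equation}\label{eq:cov}
\phi^{\xi'}_{\Lambda_n}[f]-\phi^\xi_{\Lambda_n}[f]=4\Cov_\mu[f,g].
\end{equation}

\emph{Step 2: The dynamics.}
Call the edges of $\Lambda_{n-2K}$ \emph{active}. For each active edge $e$, fix an endpoint $x_e$, set $B_e=x_e+\Lambda_{2K}\subseteq\Lambda_n$, and let $\chi_e$ be the indicator of the translate of $\UC_{K,K}$ by $x_e$. It does not depend on the state of $e$, and Theorem \ref{thm:UC} gives
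\begin{equation}\label{eq:chi}
\mu[\chi_e=0]\leq Ce^{-cK}.
\end{equation}
Let $(P_t)_{t\geq0}$ be the semigroup of the Markov chain in which an active edge $e$
\[
\text{opens at rate }\chi_e(\omega)\qquad\text{and closes at rate }\chi_e(\omega)\frac{\mu[\omega\setminus e]}{\mu[\omega\cup e]},
\]
while the other edges never change. The chain is reversible for $\mu$, with Dirichlet form
\[
\mathcal E(u)=\sum_{e\text{ active}}\mu\big[\chi_e\id_{e\notin\omega}(\nabla_eu)^2\big].
\]
By \eqref{eq:odds}, all rates are at most $a=\max\{1,1/v\}$. When $\chi_e=1$, Lemma \ref{lem:screen} shows that the edges of $B_e$ decide whether the endpoints of $e$ are connected in $\omega\setminus e$. Thus the rates at $e$ depend only on $\omega|_{B_e}$.

\emph{Step 3: Finite speed of propagation.}
Let $u_t=P_tf$, which takes values in $[0,1]$. We claim that there is $c_0=c_0(d,p)>0$ such that
\begin{equation}\label{eq:speed}
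\max_\omega|\nabla_{e_0}u_t(\omega)|\leq e^{-K}\qquad\text{for all inactive $e_0$ and all }t\leq T:=c_0K .
\end{equation}
For $e_0=e_*$, the left-hand side vanishes. For any other inactive $e_0$, start two copies of the chain from configurations differing only at $e_0$. Drive them by the same Poisson clocks of rate $a$ and the same uniform marks. An active edge $e$ can disagree for the first time only at a ring of its clock, and only if some edge of $B_e$ already disagrees.

A disagreement in $\Lambda_{n-r}$ at time $t$ therefore requires distinct edges $e_1,\dots,e_j$, with $e_{i-1}\in B_{e_i}$ and $e_j\in\Lambda_{n-r}$, whose clocks ring in this order before time $t$. As $e_0$ has an endpoint outside $\Lambda_{n-2K}$, we have $2Kj\geq r-2K$. Hence
\[
j\geq j_0:=\lceil r/(4K)\rceil\geq K^{d+1}/4\geq K .
\]
A union bound over the first $j_0$ edges bounds the probability of such a disagreement by
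\[
(CK^d)^{j_0}\frac{(aT)^{j_0}}{j_0!}\leq\Big(\frac{eCac_0K^{d+1}}{j_0}\Big)^{j_0}\leq(4eCac_0)^{j_0}.
\]
This proves \eqref{eq:speed} for $c_0$ small enough.

\emph{Step 4: Relaxation.}
Apply \eqref{eq:Pclosed} to $u_t$ for $t\leq T$. The active edges with $\chi_e=0$ are controlled by \eqref{eq:chi}, and the inactive edges by \eqref{eq:speed}. This gives
\[
\Var_\mu[u_t]\leq\mathcal E(u_t)+\varepsilon,\qquad\varepsilon=Cn^de^{-cK}.
\]
Consequently $\frac{d}{dt}\Var_\mu[u_t]=-2\mathcal E(u_t)\leq-2\Var_\mu[u_t]+2\varepsilon$, and so $\Var_\mu[u_T]\leq e^{-2T}+\varepsilon$. Since $e_*$ never changes, $P_Tg=g$. By reversibility,
\[
|\Cov_\mu[f,g]|=|\Cov_\mu[u_T,g]|\leq\Var_\mu[u_T]^{1/2}\leq Cn^{d/2}e^{-cK}.
\]
By \eqref{eq:cov}, this bounds the effect of one merge. Any partition can be turned into the wired one by at most $|\partial\Lambda_n|$ merges, and the triangle inequality finishes the proof.
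\end{proof}

A second use of unique crossings improves the rate.

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to prove \eqref{eq:main} for $q>0$, since the constants do not depend on $q$. Let $k=\lceil M(\log n)^{d+2}\rceil$. Choose $M=M(d,p)$ so large that, in all boxes of size at most $2n$, the error terms in Theorem \ref{thm:UC} and in Proposition \ref{prop:stretched} with $r=k$ are at most $1/4$. For $m\geq n$, set
\[
\Delta(m)=\max_\xi\phi^\xi_{\Lambda_m}[A]-\min_\xi\phi^\xi_{\Lambda_m}[A].
\]
By \eqref{eq:SMP}, $\Delta$ is non-increasing.

Suppose that $m+2k\leq2n$, and take boundary conditions $\xi,\xi'$ on $\Lambda_{m+2k}$. By Proposition \ref{prop:stretched}, we can couple $\omega\sim\phi^\xi_{\Lambda_{m+2k}}$ and $\omega'\sim\phi^{\xi'}_{\Lambda_{m+2k}}$ so that they agree on $\Lambda_{m+k}$ with probability at least $3/4$. Moreover, $\omega\in\UC_{m,k}$ with probability at least $3/4$. By Lemma \ref{lem:screen}, the partitions $\zeta,\zeta'$ that they induce on $\partial\Lambda_m$ coincide with probability at least $1/2$. Applying \eqref{eq:SMP} to each marginal,
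\[
\big|\phi^\xi_{\Lambda_{m+2k}}[A]-\phi^{\xi'}_{\Lambda_{m+2k}}[A]\big|=\Big|\E\big[\phi^\zeta_{\Lambda_m}[A]-\phi^{\zeta'}_{\Lambda_m}[A]\big]\Big|\leq\tfrac12\Delta(m).
\]
Iteration gives $\Delta(2n)\leq2^{-\lfloor n/(2k)\rfloor}$, which is \eqref{eq:main}.

Every Gibbs measure, and every $\phi^\xi_G$ with $G\supseteq\Lambda_{2n}$, assigns to $A$ a probability in one and the same interval of length $\Delta(2n)$. Letting $n\to\infty$ with $A$ fixed gives convergence and uniqueness.
\end{proof}

\subsection{Translation invariant measures: Proof of Theorem \ref{thm:invariant}}\label{sec:invariant}

We now allow any $p$. That concentration of measure can rule out phase coexistence is known for spin systems, see \cite{CR} for the case of Gaussian concentration. Here variance bounds suffice, because they hold for all edge weights.

\begin{lemma}\label{lem:pin}
Let $\mu$ be a random-cluster measure with $q\in(0,1]$, and let $S$ be a set of edges of common weight $w$. For any $F$,
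\[
\big|\mu[F]-\mu[F\mid S\text{ closed}]\big|\leq2\|F\|\sqrt{|S|w/q},\qquad
\big|\mu[F]-\mu[F\mid S\text{ open}]\big|\leq2\|F\|\sqrt{|S|/w}.
\]
\end{lemma}

\begin{proof}
Let $\mu_t$ be the measure in which the edges of $S$ have weight $tw$. Then $\mu_1=\mu$, and the two conditioned measures are the limits $t\to0$ and $t\to\infty$. With $N=|\omega\cap S|$,
\[
\Big|\frac{d}{dt}\mu_t[F]\Big|=\frac1t\big|\Cov_{\mu_t}[F,N]\big|\leq\frac{\|F\|}{t}\Var_{\mu_t}[N]^{1/2}.
\]
By \eqref{eq:Popen} and \eqref{eq:odds}, $\Var_{\mu_t}[N]\leq\mu_t[N]\leq|S|tw/q$. Integrating over $(0,1)$ gives the first bound. By \eqref{eq:Pclosed} and \eqref{eq:odds}, $\Var_{\mu_t}[N]\leq\mu_t[|S|-N]\leq|S|/(tw)$. Integrating over $(1,\infty)$ gives the second.
\end{proof}

Let $S$ consist of the edges of $\Lambda_n$ with an endpoint in $\partial\Lambda_n$. Conditioned on $S$ being closed, $\phi^\xi_{\Lambda_n}$ does not depend on $\xi$. The same holds conditioned on $S$ being open, because $\partial\Lambda_n$ is connected. Hence, for all $\xi,\xi'$ and all functions $F$ of the edges of $\Lambda_n$,
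\begin{equation}\label{eq:surface}
\big|\phi^\xi_{\Lambda_n}[F]-\phi^{\xi'}_{\Lambda_n}[F]\big|\leq4\|F\|\sqrt{2d\gamma|\partial\Lambda_n|},\qquad\gamma=\min\{v/q,\,1/v\}.
\end{equation}
This extends to $q=0$, with $\gamma=1/v$. By averaging, it also holds with any two Gibbs measures on the left.

Suppose that $f$ takes values in $[0,1]$ and depends on $s$ edges. Each edge then affects at most $s$ of the translates $f_x$. For finitely supported $(a_x)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:translates}
\Big\|\sum_xa_xf_x\Big\|^2\leq s^2\sum_xa_x^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:invariant}]
Let $f$ be as above, depending on the edges of $\Lambda_R$, and let $\nu,\nu'$ be translation invariant Gibbs measures. Apply \eqref{eq:surface} and \eqref{eq:translates} to $F=\sum_{x\in\Lambda_{n-R}}f_x$. This yields
\[
|\nu[f]-\nu'[f]|\leq4s\sqrt{2d\gamma\,|\partial\Lambda_n|/|\Lambda_{n-R}|}\xrightarrow[n\to\infty]{}0,
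\]
so $\nu=\nu'$. Every subsequential limit of the torus measures is translation invariant, and is Gibbs by \eqref{eq:SMP}. Therefore $\phi_{\Z^d}$ exists and the torus measures converge to it.

The bound $\Var[F]\leq\|F\|^2$ for local $F$ passes to the limit. Together with \eqref{eq:translates} and duality in $\ell^2$, it gives
\[
\sum_x\Cov_{\phi_{\Z^d}}[g,f_x]^2\leq s^2\Var_{\phi_{\Z^d}}[g]
\]
for every local $g$. These covariances thus tend to zero, which is mixing.

Finally, let $\phi_{\mathbb T}$ be the measure on a large torus $\mathbb T$. By translation invariance and Proposition \ref{prop:poincare},
\begin{equation}\label{eq:lip}
\Big|\frac{d\,\phi_{\mathbb T}[f]}{d\log v}\Big|=\frac1{|\mathbb T|}\Big|\Cov_{\phi_{\mathbb T}}\Big[\sum_{x\in\mathbb T}f_x,|\omega|\Big]\Big|\leq\frac{s\sqrt{|\mathbb T|}\sqrt{d|\mathbb T|}}{|\mathbb T|}=s\sqrt d .
\end{equation}
The resulting Lipschitz bound survives the limits $q\downarrow0$ and $|\mathbb T|\to\infty$.
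\end{proof}

\subsection{Proof of Theorem \ref{thm:UC}}\label{sec:UC}

We follow the layer by layer argument of \cite{HK,Pis}. It uses the following consequence of the Grimmett--Marstrand theorem \cite{GM}.

\begin{lemma}[{\cite[Lemma 7.78]{Gri99}}]\label{lem:slab}
For $d\geq3$ and $p>p_c$, there exist $h\in\mathbb N$ and $\delta>0$ such that, for every $r\geq1$, any two vertices of $[-r,r]^{d-1}\times[0,h]$ are connected within this set with $\Prb_p$-probability at least $\delta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:UC}]
Revealing edges one at a time shows that, given the states of any set of edges, the remaining edges of the annulus stochastically dominate $\Prb_p$.

Let $d\geq3$. For $r>h$, the shell $H_r=\{x:r-h\leq|x|_\infty\leq r\}$ is a union of $2d$ plates as in Lemma \ref{lem:slab}. Any two of them intersect, or both intersect a third. By the Harris inequality, any two vertices of $H_r$ are connected in $H_r$ with $\Prb_p$-probability at least $\delta^3$.

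Let $J=\lfloor k/(h+1)\rfloor$ and $r_j=m+k-j(h+1)$ for $0\leq j\leq J$. Write $\omega_j$ for the restriction of $\omega$ to $E(\Lambda_{m+k})\setminus E(\Lambda_{r_j})$. For $x,y\in\partial\Lambda_{m+k}$, let $\mathcal D_j$ be the event that, in $\omega_j$, both $x$ and $y$ are connected to $\partial\Lambda_{r_j}$ but not to each other. Then $\mathcal D_{j+1}\subseteq\mathcal D_j$.

Given $\omega_j\in\mathcal D_j$ with $j<J$, pick $x',y'\in\partial\Lambda_{r_j}$ connected in $\omega_j$ to $x$ and $y$, respectively. The edges of $H_{r_j}$ are recorded by $\omega_{j+1}$ but not by $\omega_j$. They connect $x'$ to $y'$ with conditional probability at least $\delta^3$, in which case $\mathcal D_{j+1}$ fails. Hence $\mu[\mathcal D_J]\leq(1-\delta^3)^J$. If $\UC_{m,k}$ fails, then $\mathcal D_J$ occurs for some pair $x,y$, and a union bound concludes.

For $d=2$, an open circuit in the annulus surrounding $\Lambda_m$ implies $\UC_{m,k}$. The existence of such a circuit is an increasing event. Under $\Prb_p$ it fails with probability at most $C(m+k)e^{-ck}$, by exponential decay in the subcritical dual percolation \cite{Gri99}.
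\end{proof}

\section{Absence of interfaces: Proof of Theorem \ref{thm:interface}}\label{sec:interface}

For general $p$, an annulus may have many crossing clusters. We show that their number is nevertheless small compared with its surface area, and that this gives an approximate form of screening. In this section $q>0$, and constants may depend on $d$, $p$, $q$ and $f$. We write $|\zeta|$ for the number of classes of a partition $\zeta$.

\begin{lemma}\label{lem:coarsen}
If $\zeta^*$ is a coarser partition of $\partial\Lambda_m$ than $\zeta$, then for any $F$,
\[
\big|\phi^\zeta_{\Lambda_m}[F]-\phi^{\zeta^*}_{\Lambda_m}[F]\big|\leq4\|F\|\sqrt{(|\zeta|-|\zeta^*|)/q}.
\]
\end{lemma}

\begin{proof}
Add to $\Lambda_m/\zeta$ a set $S$ of $|\zeta|-|\zeta^*|$ edges of weight $1$ whose contraction gives $\Lambda_m/\zeta^*$. Then apply both parts of Lemma \ref{lem:pin}.
\end{proof}

\begin{lemma}\label{lem:few}
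For every $\varepsilon>0$, there exists $k$ such that, for all large $m$, the number $X$ of crossing clusters of $\Ann_{m,k}$ satisfies $\phi_{\Z^d}[X]\leq\varepsilon m^{d-1}$.
\end{lemma}

\begin{proof}
The measure $\phi_{\Z^d}$ is translation invariant, and it has finite energy by \eqref{eq:odds}. By the Burton--Keane theorem \cite{BK}, it has at most one infinite cluster.

Fix $\ell$. For $r>\ell$, let $\mathcal B_r$ be the event that two distinct clusters of $\omega|_{\Lambda_r}$ join $\Lambda_\ell$ to $\partial\Lambda_r$. These events decrease in $r$, and on their intersection there are two infinite clusters. We may thus choose $r$ with $|\Lambda_\ell|\,\phi_{\Z^d}[\mathcal B_r]\leq1$. Set $k=2r+2$.

For large $m$, cover $\partial\Lambda_{m+r+1}$ by at most $C(m/\ell)^{d-1}$ boxes $z+\Lambda_\ell$ centred on it. Each box $z+\Lambda_r$ lies in the annulus. Every crossing cluster meets some $z+\Lambda_\ell$ and joins it to $z+\partial\Lambda_r$. For given $z$, at most $|\Lambda_\ell|$ crossing clusters do so, and at most one unless the translate of $\mathcal B_r$ occurs. Hence $\phi_{\Z^d}[X]\leq2C(m/\ell)^{d-1}$, and we take $\ell$ large.
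\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:interface}]
We may assume that $f$ is $[0,1]$-valued. Fix $\varepsilon>0$, let $k$ be given by Lemma \ref{lem:few}, and let $n$ be large.

A function of the edges of $\Lambda_{3n}$ that is $1$-Lipschitz for the Hamming distance has $\|F\|\leq Cn^{d/2}$. By \eqref{eq:surface} and Kantorovich--Rubinstein duality, we can couple $\omega\sim\phi_{\Z^d}$ and $\omega'\sim\nu$ on $\Lambda_{3n}$ so that they disagree on at most $Cn^{d-1/2}$ edges on average. The annuli $\Ann_{2n+ik,k}$ with $0\leq i<\lfloor n/k\rfloor$ are edge-disjoint. Hence there is a deterministic $m\in[2n,3n-k]$ for which the number $D$ of disagreements in $\Ann_{m,k}$ satisfies $\E[D]\leq Ckn^{d-3/2}$.

Both marginals are mixtures over boundary conditions on $\Lambda_{3n}$. We enlarge the coupling by sampling each boundary condition from its conditional law given the corresponding configuration. Let $\zeta,\zeta'$ be the partitions then induced on $\partial\Lambda_m$. By \eqref{eq:SMP}, for any function $F$ of the edges of $\Lambda_m$,
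\[
\phi_{\Z^d}[F]-\nu[F]=\E\big[\phi^\zeta_{\Lambda_m}[F]-\phi^{\zeta'}_{\Lambda_m}[F]\big].
\]

Let $\zeta^*$ be the partition of $\partial\Lambda_m$ induced by $(\omega\cup\omega')|_{\Ann_{m,k}}$ when all of $\partial\Lambda_{m+k}$ is wired. It is coarser than both $\zeta$ and $\zeta'$. Let $X$ be the number of crossing clusters of $\omega$. The partition induced by $\omega|_{\Ann_{m,k}}$ alone has at least $|\zeta|$ classes. Wiring the outer boundary removes at most $X$ classes from it, and opening one further edge removes at most one. Therefore $|\zeta|-|\zeta^*|\leq X+D$. Changing an edge alters the number of crossing clusters by at most one, so the same argument gives $|\zeta'|-|\zeta^*|\leq X+2D$. By Lemma \ref{lem:coarsen} and Jensen's inequality,
\[
\big|\phi_{\Z^d}[F]-\nu[F]\big|^2\leq C\|F\|^2\,\E[X+2D]\leq C\|F\|^2\big(\varepsilon n^{d-1}+kn^{d-3/2}\big).
\]

Take $F=\sum_{x\in\Lambda_n}a_xf_x$ with $a_x=\nu[f_x]-\phi_{\Z^d}[f]$. Then \eqref{eq:translates} yields
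\[
\sum_{x\in\Lambda_n}a_x^2\leq C\big(\varepsilon n^{d-1}+kn^{d-3/2}\big).
\]
As $C$ does not depend on $\varepsilon$, the first claim follows. If $\nu$ is invariant under $d-1$ independent translations, then $a_x=a_0$ for at least a constant times $n^{d-1}$ points of $\Lambda_n$. Thus $a_0=0$ for every local $f$, and $\nu=\phi_{\Z^d}$.
\end{proof}

\section{Consequences for the arboreal gas}\label{sec:forest}

The arboreal gas with parameter $\beta>0$ gives each spanning forest $\omega$ of $G/\xi$ a probability proportional to $\beta^{|\omega|}$. The case $\beta=1$ is the uniform forest. We define its Gibbs measures as in the introduction. On $\Z^2$ its translation invariant limits have no infinite tree \cite{BCHS}, while for $d\geq3$ the torus limits percolate at large $\beta$ \cite{BCH}. Halberstam and Hutchcroft \cite{HH} showed that a translation invariant Gibbs measure has at most one infinite tree when $d=3,4$. The next theorem shows that, for given $d$ and $\beta$, these results all concern a single measure.

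\begin{theorem}\label{thm:forest}
For any $d\geq2$ and $\beta>0$, the arboreal gas on $\Z^d$ has exactly one translation invariant Gibbs measure. It is the limit of the measures on the tori $(\Z/N\Z)^d$ and is mixing under translations. Its local expectations are locally Lipschitz in $\beta$.
\end{theorem}

\begin{proof}
On a finite graph with vertex set $V$, we have $\kappa(\omega)+|\omega|\geq|V|$, with equality exactly for forests. The arboreal gas is therefore the limit of the random-cluster measure as $q\downarrow0$ with $v=\beta q$. Along this limit, $\gamma\leq\beta$ in \eqref{eq:surface}. Hence the arboreal gas satisfies \eqref{eq:SMP}, the bound $\Var[F]\leq\|F\|^2$, and \eqref{eq:surface} with $\gamma=\beta$. The proof of Theorem \ref{thm:invariant} uses only these facts, with $\log\beta$ replacing $\log v$ in \eqref{eq:lip}.
\end{proof}

\appendix

\section{The Poincar\'e inequalities: Proof of Proposition \ref{prop:poincare}}\label{sec:poincare}

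Log-concavity of the random-cluster polynomial for $q\leq1$ is due to Br\"and\'en and Huh \cite{BH} and to Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}. The latter authors deduced a rapidly mixing sampler, and bounds for the single edge dynamics appear in \cite{CCCYZ}. To obtain the exact form that we need, we use the Bochner method of \cite{BCDP}; compare \cite{KKO} for continuum gases. We claim no novelty in this appendix.

\begin{lemma}\label{lem:bochner}
Let $\pi$ be a strictly positive probability measure on the subsets $\eta$ of a finite set $E$. Put $b_e(\eta)=\id_{e\notin\eta}\,\pi[\eta\cup e]/\pi[\eta]$ and $b_{ee'}(\eta)=b_e(\eta)b_{e'}(\eta\cup e)$. Suppose that the symmetric matrix $(b_eb_{e'}-b_{ee'})_{e,e'}$ is positive semidefinite for every $\eta$. Then, for any $F$,
\[
\Var_\pi[F]\leq\mathcal Q(F):=\sum_e\pi\big[\id_{e\in\eta}(\nabla_eF)^2\big].
\]
\end{lemma}

\begin{proof}
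Let $u_e(\eta)=F(\eta\cup e)-F(\eta)$ and define
\[
\mathcal LF=U-V,\qquad U(\eta)=\sum_eb_e(\eta)u_e(\eta),\qquad V(\eta)=\sum_{e\in\eta}u_e(\eta\setminus e).
\]
The operator $\mathcal L$ generates an irreducible chain that is reversible for $\pi$. Its Dirichlet form is $\pi[\sum_eb_eu_e^2]=\mathcal Q(F)$. For distinct $e,e'\notin\eta$, the quantity $w_{ee'}=u_e(\eta\cup e')-u_e(\eta)$ is symmetric in $e$ and $e'$. For all other pairs, $b_{ee'}=0$. The identity $\pi[\sum_{e\in\eta}g_e(\eta\setminus e)]=\pi[\sum_eb_eg_e]$, valid for any functions $g_e$, gives
\begin{align*}
2\pi[UV]&=\pi\Big[\sum_{e,e'}b_{ee'}\big(u_e(u_{e'}+w_{ee'})+u_{e'}(u_e+w_{ee'})\big)\Big],\\
\pi[V^2]&=\mathcal Q(F)+\pi\Big[\sum_{e,e'}b_{ee'}(u_e+w_{ee'})(u_{e'}+w_{ee'})\Big].
\end{align*}
Combining these with $U^2=\sum_{e,e'}b_eb_{e'}u_eu_{e'}$, we get
\[
\pi[(\mathcal LF)^2]=\mathcal Q(F)+\pi\Big[\sum_{e,e'}b_{ee'}w_{ee'}^2\Big]+\pi\Big[\sum_{e,e'}(b_eb_{e'}-b_{ee'})u_eu_{e'}\Big]\geq\mathcal Q(F).
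\]
Applied to an eigenfunction of $-\mathcal L$ with eigenvalue $\lambda$, this reads $\lambda^2\geq\lambda$. The spectral gap is thus at least $1$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poincare}]
We apply Lemma \ref{lem:bochner} twice. Each time, we find an equivalence relation $\approx$ on $E\setminus\eta$ such that, for distinct $e,e'\notin\eta$, we have $b_{ee'}=qb_eb_{e'}$ if $e\approx e'$ and $b_{ee'}=b_eb_{e'}$ otherwise. It follows that
\[
b_eb_{e'}-b_{ee'}=b_eb_{e'}\big(q\id_{e=e'}+(1-q)\id_{e\approx e'}\big),
\]
which is positive semidefinite because $0<q\leq1$.

For \eqref{eq:Popen}, take $\eta=\omega$. By \eqref{eq:odds}, opening $e$ multiplies $b_{e'}$ by $q$ if $e$ and $e'$ join the same two distinct clusters of $\omega$, and leaves it unchanged otherwise. This defines the equivalence relation.

For \eqref{eq:Pclosed}, take $\eta=E\setminus\omega$. For $e'\in\omega$, the rate $b_{e'}$ is $1/v_{e'}$ if $e'$ lies on a cycle of $\omega$, and $q/v_{e'}$ otherwise. Closing $e$ therefore multiplies $b_{e'}$ by $q$ if $e'$ lies on a cycle and every such cycle contains $e$, and leaves it unchanged otherwise. This condition says that
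\[
\kappa(\omega\setminus\{e,e'\})-\kappa(\omega\setminus e)-\kappa(\omega\setminus e')+\kappa(\omega)=1,
\]
so it is symmetric in $e$ and $e'$. It thus holds precisely when $e$ and $e'$ lie on the same non-empty set of cycles, which again defines an equivalence relation.
\end{proof}

\end{document}
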